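\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}
\title{Exponentially Many Stable Equilibria for the Poisson--Nernst--Planck--Cahn--Hilliard Equations with Steric Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Simulations of the Poisson--Nernst--Planck--Cahn--Hilliard (PNPCH) equations for concentrated electrolytes often settle into irregular patterns. Physical arguments predict that free energies of this type have a number of metastable states that is exponential in the volume. We prove this for a binary monovalent electrolyte in three dimensions, without fixed charges or any other external pinning. The steric energy is assumed nonconvex with unequal self-interactions, the gradient coefficient is small, and the mean concentration lies in an interval just above the onset of phase coexistence. Then every sufficiently large periodic cube of side $L$ carries at least $e^{S_0L^3}$ geometrically distinct equilibria with the same mass, where $S_0>0$ does not depend on $L$. Each is a strict local minimizer of the free energy up to translations and is stable under the dynamics. The energy barriers between them are bounded below independently of $L$. The equilibria are crystals of charged droplets with disordered vacancies. They persist as stationary states of the energy stable scheme of Qian, Wang, and Zhou on fine grids. The same result holds for the diffuse-interface Ohta--Kawasaki energy.
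\end{abstract}

\section{Introduction}
Concentrated electrolytes and ionic liquids organize themselves on the nanometer scale. A continuum description is obtained by adding two terms to the free energy of the Poisson--Nernst--Planck theory. One is a quadratic steric energy~\cite{HLLE}, which by itself can make the evolution ill-posed~\cite{Gav}. The other is a regularizing gradient energy~\cite{GY,GLE}. In the absence of fixed charges, the result is the Poisson--Nernst--Planck--Cahn--Hilliard (PNPCH) system
\begin{equation}\label{pnpch}
\left\{\begin{aligned}
&\partial_t c^m=\epsilon^m\nabla\cdot\Big[c^m\nabla\Big(z^m\psi+\log c^m+\sum_n g^{mn}c^n-\sigma\Delta c^m\Big)\Big],\\
&-\kappa\Delta\psi=\sum_m z^mc^m ,
\end{aligned}\right.
\end{equation}
for the concentrations $c^m$ and the potential $\psi$. Here $z^m$ are the valences, $G=(g^{mn})$ is the steric matrix, and $\epsilon^m,\sigma,\kappa$ are positive constants.

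Qian, Wang, and Zhou~\cite{QWZ} designed a positive and energy stable scheme for this system and followed its relaxation from random data. The computed free energy showed metastable plateaus, and some of the final states were irregular. One would like to know whether irregular states can be true stable equilibria, and how many of them a large sample has. The question concerns all systems in which phase separation is frustrated by Coulomb repulsion~\cite{Mur}, including the Ohta--Kawasaki model of block copolymers~\cite{OK}. By a replica calculation, Schmalian and Wolynes~\cite{SW} predicted that such a system can have exponentially many metastable states although it contains no quenched disorder. For particle systems the corresponding expectation is discussed in~\cite{Sti}.

Rigorous work has mostly concerned ordered or energy minimizing states. For the Ohta--Kawasaki energy, we mention the uniform distribution of energy~\cite{ACO}, the onset of droplet ground states in three dimensions~\cite{KMN}, and the recent sharp lower bound by the energy of lamellae in the sharp-interface model~\cite{Reg}. Local minimizers have been obtained from the second variation~\cite{AFM}, near periodic constant mean curvature surfaces~\cite{Cri}, and as assemblies of a fixed number of droplets~\cite{RW}. Multiple stationary solutions of the steric model in one dimension are studied in~\cite{Gav}. On the line, oscillatory tails are known to produce large families of stable states~\cite{KKV}, and the interaction of infinitely many pulses has a general theory~\cite{ZM}. We know of no proof that a translation invariant Coulomb-frustrated energy in more than one dimension has exponentially many local minimizers as the volume grows with all parameters fixed.

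In this work we give such a proof for the PNPCH and Ohta--Kawasaki energies in three dimensions; see Theorems~\ref{main} and~\ref{mainOK}. The equilibria are face-centered cubic (fcc) arrays of droplets from which a disordered set of droplets has been removed. We do not construct labyrinthine states, and the range of concentrations that we treat is narrow.

The obstacle is that nothing pins the droplets. An array has soft elastic modes, and each vacancy creates a strain that decays like $|x|^{-3}$, which is not summable. A positive density of vacancies is therefore not a small perturbation in the maximum norm, uniformly in the volume. We control the strain directly on one large cell only. Since the number of equilibria on this cell is exponential in its volume, while their boundary data carry information of surface order, many of them nearly agree near the boundary. These can be tiled freely on a cell of twice the size, and the step can be repeated with summable losses. Fixing boundary patterns at a cost of surface order is a known device in symbolic dynamics~\cite{QT}. We also use the Lyapunov--Schmidt method for multi-bump solutions~\cite{FW,ZM}, lattice Green's functions as in~\cite{EOS}, and the fact that close packings remain jammed when isolated spheres are removed~\cite{TS}.

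Section~\ref{s:model} describes the model and states the results. Section~\ref{s:drop} constructs a stable droplet, and Section~\ref{s:lat} studies a lattice model with vacancies. Section~\ref{s:red} reduces the free energy to a function of the droplet positions. Section~\ref{s:eq} counts the equilibria and proves their stability. Section~\ref{s:con} contains concluding remarks.

\section{The physical model}\label{s:model}
We take two monovalent species and write $c=(c^1,c^2)$, $z=(1,-1)$, and $\one=(1,1)$. After measuring lengths in units of $\sqrt\sigma$, the free energy of \eqref{pnpch} on $\Omega=\R^3/L\Z^3$ is, up to constants,
\begin{equation}\label{F}
F[c]=\int_\Omega \frac12|\nabla c|^2+f(c)+\frac1{2\ve^3}|\nabla\psi|^2\,dx,\qquad -\Delta\psi=\ve^3z\cdot c,
\end{equation}
where
\[
\ve=(\sigma/\kappa)^{1/3},\qquad f(c)=\sum_{m=1}^2c^m(\log c^m-1)+\frac12c\cdot Gc .
\]
For a mean concentration $\bar c>0$, the state space is
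\[
\mathcal A=\Big\{c\in H^1(\Omega;\R^2):\ c^1,c^2\ge0,\ \ L^{-3}\int_\Omega c\,dx=\bar c\one\Big\}.
\]
An \emph{equilibrium} is a smooth positive $c\in\mathcal A$ for which $-\Delta c+\nabla f(c)+z\psi$ is constant. A \emph{dissipative trajectory} is a curve $c(t)\in\mathcal A$, continuous in $L^2$, with $F[c(t)]\le F[c(0)]$ for all $t$. Classical solutions of \eqref{pnpch} are dissipative trajectories, as are weak solutions that obey the energy inequality.

The matrix $G$ is symmetric with nonnegative entries. We assume that
\begin{equation}\label{G}
\det G<0,\qquad g^{11}\ne g^{22}.
\end{equation}
The first condition is necessary for multiplicity, since otherwise $F$ is strictly convex. The second says that the two ions have different sizes. Both hold for the test matrix $g^{11}=3.6$, $g^{12}=2.6$, $g^{22}=0.2$ of~\cite{QWZ}.

\begin{theorem}\label{main}
Assume \eqref{G}. There are $\theta_0,\ve_0>0$ and a compact interval $J\subset(0,\infty)$ of positive length with the following property. For $0<\ve<\ve_0$ and $\bar c\in\theta_0+\ve J$, there are $S_0,b_0,L_0>0$ such that, for every $L\ge L_0$, the set $\mathcal A$ contains a family of at least
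\[
\exp(S_0L^3)
\]
equilibria, no two of which are related by an isometry of $\Omega$. Moreover:
\begin{enumerate}
\item[(i)] Each member is a local minimizer of $F$ on $\mathcal A$ in the $L^2$ topology, strict up to translations.
\item[(ii)] Every $L^2$-continuous path in $\mathcal A$ from a member $c$ to an isometric image of another member $\tilde c$ contains a state with $F>\max\{F[c],F[\tilde c]\}+b_0$.
\item[(iii)] For each member $c$ and each $\delta>0$, every dissipative trajectory that starts sufficiently close to $c$ in $H^1$ stays within $H^1$-distance $\delta$ of the translates of $c$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{mainOK}
The conclusions of Theorem~\ref{main} hold, with $\theta_0=-1$, for the Ohta--Kawasaki energy. This is \eqref{F} with a scalar field $c$ of mean $\bar c$ and arbitrary sign, with $f(c)=\frac14(1-c^2)^2$ and $-\Delta\psi=\ve^3(c-\bar c)$.
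\end{theorem}

\section{The single droplet}\label{s:drop}
\subsection{The two phases}
For $\theta>0$, set
\[
W_\theta(c)=f(c)-f(\theta\one)-\nabla f(\theta\one)\cdot(c-\theta\one).
\]
We write $f''$ for the Hessian of $f$.

\begin{lemma}\label{wells}
There is $\theta_0>0$ such that $W=W_{\theta_0}$ is nonnegative and has exactly two zeros, $p=\theta_0\one$ and $q\in(0,\infty)^2$. The matrices $H=f''(p)$ and $f''(q)$ are positive definite, and
\[
Q:=z\cdot(q-p)\ne0,\qquad \beta:=(q-p)\cdot H\one>0 .
\]
The equation $U''=\nabla W(U)$ has a positive solution on $\R$ that converges exponentially to $q$ at $-\infty$ and to $p$ at $+\infty$. The operator $-d^2/ds^2+f''(U)$ is nonnegative, and $0$ is an isolated simple eigenvalue with eigenfunction $U'$. Moreover $U'(0)\neq0$.
\end{lemma}
\begin{proof}
Note that $g^{12}>0$. With $x=c/\theta$,
\[
W_\theta(c)/\theta\ge\sum_m(x_m\log x_m-x_m+1)+\theta g^{12}(x_1-1)(x_2-1).
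\]
If the last product is negative, one factor lies in $[-1,0]$, and its modulus is at most a constant times the sum. Hence $W_\theta\ge0$ for small $\theta$. For large $\theta$, the matrix $f''(\theta\one)=\theta^{-1}I+G$ is indefinite. Thus $\theta_0=\sup\{\theta:W_\theta\ge0\}$ is positive and finite, and $W\ge0$.

If $Hv=0$ with $v\neq0$, the cubic term of $W(p+sv)$ must vanish. Then $v_1^3+v_2^3=0$, so $v$ is parallel to $z$, and $Hz=0$ gives $g^{11}=g^{22}$. Hence $H$ is positive definite. For $\theta>\theta_0$ close to $\theta_0$, the function $W_\theta$ has a negative minimum, attained in a bounded set and away from $p$. In the limit we obtain a zero $q\ne p$ of $W$. It is interior because of the logarithms.

Let $h_m(s)=\log s+g^{mm}s$ and $T_m(s)=h_m^{-1}(\partial_mf(p)-g^{12}s)$. The critical points of $W$ are the points $(s,T_2(s))$ with $s$ a fixed point of the increasing map $T=T_1\circ T_2$. At such a point, $\det f''=h_1'h_2'(1-T')$. The Schwarzian derivative of $h_m$ is
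\[
\frac{1+4g^{mm}s}{2s^2(1+g^{mm}s)^2}>0.
\]
So $T$ has negative Schwarzian derivative, which means that $(T')^{-1/2}$ is strictly convex. Thus $T'=1$ at no more than two points. Between two minimizers of $s\mapsto\min_{c^2}W(s,c^2)$ lies a third fixed point. By Rolle's theorem, $W$ has no third zero, and $T'\ne1$ at $q^1$. Hence $f''(q)$ is positive definite. Since $T_2$ is decreasing, the components of $q-p$ have opposite signs, so $Q\ne0$. From $\nabla f(q)=\nabla f(p)$ we get
\[
\beta=\sum_m\big(q^m/\theta_0-1-\log(q^m/\theta_0)\big)>0.
\]

In the variables $(c^1,-c^2)$, the function $W$ is submodular and its zeros are ordered. Truncation to the rectangle with corners $p$ and $q$ therefore increases neither $W$ nor the gradient energy. A continuous nonnegative potential with two zeros on a compact convex set admits a connection that minimizes $\int\frac12|U'|^2+W(U)$; see~\cite{MS}. By truncation, this $U$ also minimizes among all positive curves. So it solves the equation, and the operator is nonnegative. Its essential spectrum is positive, and $U'$ lies in its kernel. If $\xi$ is in the kernel, so is $(|\xi_1|,-|\xi_2|)$, because $g^{12}>0$. By the strong maximum principle, either $\xi=0$ or $\xi_1$ vanishes nowhere. The kernel is thus one-dimensional, and $U'(0)\ne0$.
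\end{proof}

\subsection{Existence, stability, and far field}
A droplet is a decaying radial solution $Y=(y,\psi)$ on $\R^3$ of
\begin{equation}\label{EL}
-\Delta y+\nabla W_\theta(c)+z\psi=0,\qquad-\Delta\psi=\ve^3z\cdot y,\qquad c=\theta\one+y .
\end{equation}
Its second variation is
\[
\mathcal Q(\eta)=\int|\nabla\eta|^2+f''(c)\eta\cdot\eta+\ve^3(z\cdot\eta)(-\Delta)^{-1}(z\cdot\eta)\,dx .
\]

\begin{proposition}\label{drop}
There are $\ve_0$ and $J$ such that, for $\ve<\ve_0$ and $\bar c\in\theta_0+\ve J$, there is a smooth family of droplets $Y_\theta=(y_\theta,\psi_\theta)$ with $c>0$, defined for $\theta$ near $\bar c$, with the following properties.
\begin{enumerate}
\item[(a)] For $\theta=\bar c$ and exponentially decaying $\eta$, we have $\mathcal Q(\eta)\ge0$, with equality only on the span of the $\partial_ky_{\bar c}$.
\item[(b)] As $r=|x|\to\infty$, together with first derivatives,
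\begin{equation}\label{tail}
Y_\theta=A\,(-a,1)\frac{e^{-\alpha r}}r+O(e^{-1.4\alpha r}).
\end{equation}
Here $A\ne0$, $\alpha>0$, and $a\in\R^2$ depend smoothly on $\theta$ and satisfy
\begin{equation}\label{mode}
(f''(\theta\one)-\alpha^2)a=z,\qquad\alpha^2=\ve^3z\cdot a,\qquad\ve^3|a|^2<1 .
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\Gamma=\int|U'|^2$. Let $\varrho$ range over the interval on which
\[
4\Gamma\le Q^2\varrho^3\le11\Gamma.
\]
All estimates below are uniform in $\varrho$ as $\ve\to0$. Set
\[
r_0=\varrho/\ve,\qquad\alpha_0^2=\ve^3z\cdot H^{-1}z,\qquad\|g\|_*=\sup e^{3\alpha_0r/4}|g|,
\]
and note that $\alpha_0r_0\to0$. Let $U_\ve=U(r-r_0)$ for $r\ge2$, joined smoothly to the constant $q$ on $r\le1$.

\emph{Step 1: Existence.} We seek a solution with
\[
y=U_\ve-p+\ve\eta,\qquad\theta=\theta_0+\ve\vartheta,\qquad\eta(r_0)\cdot U'(0)=0,
\]
where the radial function $\eta$ and the number $\vartheta$ are the unknowns. Define
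\[
\mathcal B(\eta,\vartheta)=-\Delta\eta+f''(U_\ve)\eta+\vartheta(f''(U_\ve)-H)\one .
\]
We claim that $\|\eta\|_*+\|\nabla\eta\|_*+|\vartheta|\le C\|\mathcal B(\eta,\vartheta)\|_*$. If not, take a sequence with $\ve\to0$, left side equal to $1$, and right side tending to $0$. Near $r=r_0$ we get a bounded limit solving
\[
-\eta''+f''(U)\eta+\vartheta(f''(U)-H)\one=0\quad\text{on }\R.
\]
Testing with $U'$ gives $\beta\vartheta=0$. Then $\eta$ decays, so it is a multiple of $U'$, and the side condition makes it zero. By interior estimates, the weighted modulus of $\eta$ stays bounded below at some points, and these move away from the interface. Recentering there gives a nonzero bounded solution of $-\Delta\eta+f''(p)\eta=0$ or of $-\Delta\eta+f''(q)\eta=0$, which is impossible. This proves the claim. Together with the side condition, $\mathcal B$ is a compact perturbation of an isomorphism, so it is invertible.

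Let $N=\nabla W_\theta(c)-Hy$. Given the first equation of \eqref{EL}, the second is equivalent to
\begin{equation}\label{psi}
\psi=\ve^3(-\Delta+\alpha_0^2)^{-1}\big[z\cdot H^{-1}(\Delta y-N)\big].
\end{equation}
We use \eqref{psi} to define $\psi$. In the norm $\|\cdot\|_*$, the operator $\ve^3(-\Delta+\alpha_0^2)^{-1}$ is bounded and its product with $\Delta$ is $O(\ve^3)$. It maps $|U_\ve-p|$ to a function of size $O(\ve^3r_0^2)=O(\ve)$. On bounded sets of $(\eta,\vartheta)$,
\[
|\partial_\eta N|\le C\ve(|U_\ve-p|+\ve),\qquad|\partial_\vartheta N|\le C\ve(|U_\ve-p|+\ve|\eta|).
\]
At $(\eta,\vartheta)=0$ we have $-z\cdot H^{-1}N=Q\,1_{\{r<r_0\}}+O(e^{-|r-r_0|/C})$. Hence $\psi/\ve$ has Lipschitz constant $O(\ve)$ as a function of $(\eta,\vartheta)$, and
\[
\psi/\ve=\ve^2Q(-\Delta+\alpha_0^2)^{-1}1_{\{r<r_0\}}+O(\ve).
\]
This is bounded, and it tends to $Q\varrho^2/3$ near $r=r_0$. The first equation of \eqref{EL} reads
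\[
\mathcal B(\eta,\vartheta)=\ve^{-1}\big(\Delta U_\ve-\nabla W(U_\ve)\big)-z\psi/\ve+\mathcal N(\eta,\vartheta).
\]
The Taylor remainder $\mathcal N$ and its Lipschitz constant are $O(\ve)$ on bounded sets. The first term on the right is $2U'(r-r_0)/(\ve r)$ for $r\geq 2$, and it is bounded. The contraction principle gives a bounded solution $(\eta,\vartheta)$ that depends continuously on $\varrho$. Passing to the limit near $r_0$ and testing with $U'$, we find
\[
\beta\vartheta=2\Gamma/\varrho+Q^2\varrho^2/3+o(1).
\]
The leading term is strictly increasing in $\varrho$ on our interval. So the values of $\vartheta$ cover a fixed interval $J$ for all small $\ve$. Given $\bar c\in\theta_0+\ve J$, we fix $\varrho$ so that $\theta=\bar c$.

\emph{Step 2: Stability.} Expand $\eta$ in spherical harmonics, with radial coefficients $\xi(r)/r$ where $\xi(0)=0$. Let $\mathcal S=-d^2/dr^2+f''(c)$. In this step, integrals and norms refer to $dr$ on $(0,\infty)$. The part of $\mathcal Q$ of degree $l$ is
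\[
\mathcal Q_l(\xi)=\langle\mathcal S\xi,\xi\rangle+l(l+1)\int\frac{|\xi|^2}{r^2}+\mathcal C_l(\xi),
\]
with a Coulomb term $\mathcal C_l\ge0$. Since $c=U(r-r_0)+O(\ve)$, Lemma~\ref{wells} gives
\begin{equation}\label{gap}
\langle\mathcal S\zeta,\zeta\rangle\ge C^{-1}\|\zeta\|_{H^1}^2\qquad\text{if }\zeta\perp U'(\cdot-r_0).
\end{equation}
By translation invariance, $rc'$ is a null vector of the bilinear form of $\mathcal Q_1$. It is not orthogonal to $U'(\cdot-r_0)$. So \eqref{gap} shows that $\mathcal Q_1\ge0$, with kernel spanned by $rc'$.

For the other degrees, differentiate the radial equation to get
\[
\mathcal S(rc')=-2c'/r-z\,r\psi'.
\]
On the set $|r-r_0|\le2\ve^{-1/2}$ we have $c'=U'+O(\ve)$ and $c''=U''+O(\ve)$. There Gauss's law gives $\psi'=-\ve^2(Q\varrho/3+o(1))$. Let $\xi_0=\chi\,rc'/r_0$, where $\chi$ is a standard cutoff supported in this set and equal to $1$ on its middle half. Then $\|\xi_0-U'(\cdot-r_0)\|_{L^1\cap L^2}\to0$. The cutoff contributes $O(\ve^{5/4})$ to $\|\mathcal S\xi_0\|_2$ and $O(\ve^{5/2})$ to $\langle\mathcal S\xi_0,\xi_0\rangle$. Therefore
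\[
\|\mathcal S\xi_0\|_2=o(\ve),\qquad\langle\mathcal S\xi_0,\xi_0\rangle=\ve^2\Big(-\frac{2\Gamma}{\varrho^2}-\frac{Q^2\varrho}3+o(1)\Big).
\]
Write $\xi=\lambda\xi_0+\zeta$ with $\zeta$ as in \eqref{gap}. Cross terms of size $o(\ve)|\lambda|\|\zeta\|_2$ can be absorbed. For $l\ge2$ we drop $\mathcal C_l$ and use $l(l+1)\ge6$ to obtain
\[
\mathcal Q_l(\xi)\ge\lambda^2\ve^2\Big(\frac{4\Gamma}{\varrho^2}-\frac{Q^2\varrho}3-o(1)\Big)+C^{-1}\|\zeta\|_2^2 .
\]
This is positive definite because $Q^2\varrho^3\le11\Gamma$.

For $l=0$, duality gives $\mathcal C_0(\xi)\ge2\int\varphi\,z\cdot\xi-\ve^{-3}\int\varphi'^2$ whenever $\varphi(0)=0$. Take $\varphi=-\lambda Q\ve^2\Phi(\ve r)$, where $\Phi(s)=s$ on $[0,\varrho]$, $\Phi$ decreases linearly to $0$ on $[\varrho,13\varrho]$, and $\Phi=0$ beyond. Since $\|\varphi\|_2=O(\ve^{3/2}|\lambda|)$ and $\int z\cdot\xi_0\to-Q$, we get
\[
\mathcal Q_0(\xi)\ge\lambda^2\ve^2\Big(-\frac{2\Gamma}{\varrho^2}+\frac7{12}Q^2\varrho-o(1)\Big)+C^{-1}\|\zeta\|_2^2 .
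\]
This is positive definite because $Q^2\varrho^3\ge4\Gamma$. This proves (a).

\emph{Step 3: The far field.} With $H_\theta=f''(\theta\one)$, the system \eqref{EL} is
\[
(-\Delta+\mathcal M)Y=(-N_\theta,0),\qquad\mathcal M=\begin{pmatrix}H_\theta&z\\-\ve^3z^T&0\end{pmatrix},\qquad N_\theta=\nabla W_\theta(c)-H_\theta y=O(|y|^2).
\]
Two eigenvalues of $\mathcal M$ are close to those of $H$. The third is $\alpha^2=\alpha_0^2(1+o(1))$. It satisfies \eqref{mode}, with right and left eigenvectors $(-a,1)$ and $(\ve^3a,1)$. Since $N_\theta=O(e^{-3\alpha_0r/2})$, the Yukawa representation gives \eqref{tail}, with
\[
A=-\frac{\ve^3}{4\pi(1-\ve^3|a|^2)}\int_{\R^3}\frac{\sinh\alpha r}{\alpha r}\,a\cdot N_\theta\,dx .
\]
The ball $r<r_0$ contributes $Q\varrho^3/3+o(1)$ to $A$. Outside it, $|N_\theta|\le C(|U_\ve-p|^2+\ve^2e^{-3\alpha_0r/2})$, which contributes $O(\ve+\ve^5\alpha_0^{-3})=o(1)$. So $A\ne0$.

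Finally, on radial functions with the norm $\|\cdot\|_*$, the linearization of \eqref{EL} is a compact perturbation of the invertible operator $-\Delta+\mathcal M$. It is injective by (a). The implicit function theorem gives the family $Y_\theta$, and the formula for $A$ is smooth in $\theta$.
\end{proof}

From now on $\ve$ and $\bar c$ are fixed, and constants may depend on them.

\section{The lattice model}\label{s:lat}
\subsection{Lattice preliminaries}
Let $\Lambda=\{i\in\Z^3:i_1+i_2+i_3\text{ is even}\}$ be the fcc lattice, and let $\Lambda_n=\Lambda/n\Z^3$ for even $n$. A \emph{bond} $b=(i,j)$ joins two sites at distance $\sqrt2$, and each bond is oriented once. For a displacement $u:\Lambda_n\to\R^3$, define
\[
D_bu=u_j-u_i,\qquad s_b(u)=\frac{j-i}{\sqrt2}\cdot D_bu .
\]
Let $\ell\ge20$ be an even divisor of $n$. A \emph{vacancy set} is any subset $V$ of $\ell\Z^3/n\Z^3$. The $12$ bonds at a vacancy are its \emph{spokes}, and the $24$ bonds that join two of its neighbors form its \emph{rim}. Spokes and rim bonds are called \emph{special}. All bonds other than spokes are called \emph{present}. A displacement given on $\Lambda_n\setminus V$ is extended to each vacancy by the average over its neighbors.

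Let $\mathcal T$ be the orthogonal projection of $\ell^2(\text{bonds})$ onto the space of strains $s(u)$. Set $t_b=0$ on spokes, $t_b=3/2$ on rims, and $t_b=1$ otherwise.

\begin{lemma}\label{korn}
The following hold with absolute constants.
\begin{enumerate}
\item[(a)] The strain of a spoke is a linear combination of the strains of present bonds within distance $6$ of its vacancy. Moreover $\|Du\|_2^2\le C\sum_{b\ \rm present}s_b(u)^2$.
\item[(b)] If $s(u)=\mathcal T\omega$, then $|D_bu|\le C\sum_{b'}(1+\dist(b,b'))^{-3}|\omega_{b'}|$.
\item[(c)] $\mathcal Tt=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The bonds divide space into regular tetrahedra and octahedra, each of which is infinitesimally rigid. The cells that contain the site $0$ fill the set $\{|x|_1\le2\}$. The other cells that meet this set are connected through common faces, since they cover a thin shell around it. If the strains on their edges vanish, then $u$ is an infinitesimal rigid motion at the $12$ neighbors of $0$. The same is then true at $0$, and the spokes have zero strain. This proves the first assertion.

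It remains to prove $\|Du\|_2\le C\|s(u)\|_2$ on the full lattice. The six bond directions are the edges of a tetrahedron with vertices $P_0,\dots,P_3$. For a frequency $k$, let $\mu=\max_{m,m'}|e^{ik\cdot P_m}-e^{ik\cdot P_{m'}}|$. The edges on which this difference is at least $\mu/2$ connect all four vertices, so they span $\R^3$. Thus the symbols of $Du$ and $s(u)$ are both comparable to $\mu|\hat u(k)|$.

(b) The quantity $\mu$ is comparable to the distance from $k$ to the reciprocal lattice. The $j$th derivatives of the multiplier that takes $\omega$ to $Du$ are therefore $O(\mu^{-j})$. Its dyadic piece at $\mu\sim2^{-m}$ has a kernel bounded by $C2^{-3m}(1+2^{-m}|x|)^{-4}$. Only $2^m\le Cn$ occurs on the torus. Periodizing and summing over $m$ gives the bound.

(c) Constant bond fields are orthogonal to all strains. Let $v$ be a neighbor of a vacancy at $0$. The four rim bonds $(v,v')$ at $v$ satisfy $\frac12\sum(v-v')=v$, and the twelve neighbors sum to zero. So $t-1$ exerts no force at any site.
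\end{proof}

\subsection{Bounded strain on one cell}
The leading-order energy of a droplet array will be
\[
\Phi_V(u)=\sum_{b\ \rm present}e^{-s_b(u)} .
\]

\begin{lemma}\label{seed}
There is an absolute constant $K_0$ such that, for large $\ell$ and $n=\ell^4$, and for every vacancy set $V$, the function $\Phi_V$ has a critical point with $\|Du\|_\infty\le K_0$.
\end{lemma}
\begin{proof}
For $0\le\nu\le1$, let $u$ minimize the sum of $\tau_b:=t_b^{1-\nu}e^{-s_b}$ over the present bonds. By Lemma~\ref{korn}(c), we may add $\sum t_bs_b=0$ to this function. By Lemma~\ref{korn}(a), it is then coercive and strictly convex modulo constants. So $s=s(u)$ is unique, depends continuously on $\nu$, and vanishes at $\nu=0$. Set $\tau_b=0$ on spokes. The Euler--Lagrange equation is $\mathcal T\tau=0$, so
\[
s=\mathcal T\omega,\qquad\omega=s+\tau-t .
\]
On bonds that are not special, $\omega_b=e^{-s_b}-1+s_b$. Let
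\[
M=\sup_x\|s\|_{\ell^2(B(x,\ell))}.
\]
We shall find an absolute constant $M_0$ such that $M\le2M_0$ implies $M\le M_0$ when $\ell$ is large. By continuity in $\nu$, this gives $M\le M_0$ at $\nu=1$.

Assume $M\le2M_0$, and let $C_1$ denote constants that depend on $M_0$. Then $|\omega_b|\le C_1s_b^2$ off the special bonds, and $|\omega_b|\le C_1$ on them. Hence
\begin{equation}\label{l1}
\|\omega\|_{\ell^1(B(x,\ell))}\le C_1\qquad\text{for all }x .
\end{equation}
Fix $x$. By the pigeonhole principle, there is $r\in[\ell,2\ell]$ such that the shell $\{\,|\,|\cdot-x|-r|\le\sqrt\ell\,\}$ contains no special bond and $\omega$ has $\ell^1$ norm at most $C_1\ell^{-1/2}$ on it. Put
\[
B=B(x,r),\qquad s'=\mathcal T(1_B\omega),\qquad s''=s-s'=\mathcal T(1_{B^c}\omega).
\]
Split $B^c$ into its part in the shell, the rest of $B(x,4\ell)$, and the exterior of that ball. The $\ell^2$ bound for $\mathcal T$, Lemma~\ref{korn}(b), and \eqref{l1} give
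\[
\|s''\|_{\ell^2(B)}\le C_1\big(\ell^{-1/2}+\ell^{-3/4}+\ell^{-3/2}\log n\big)=o(1).
\]
Since $\mathcal T$ is an orthogonal projection, $\langle1_B\omega-s',s'\rangle=0$. This says that
\[
\sum_B(t-\tau)s'=\sum_Bs''s'-\sum_{B^c}(s')^2 .
\]
As $\|s\|_{\ell^2(B)}+\|t-\tau\|_{\ell^2(B)}\le C_1$, we conclude that $\sum_B(t-\tau)s\le o(1)$.

On spokes, $t-\tau=0$. On present bonds, $(t_b-\tau_b)s_b\ge C^{-1}\min(s_b^2,|s_b|)$, except for an additive absolute constant on each rim bond. The number of rim bonds in $B$ is bounded by an absolute constant. Hence so is the sum of $s_b^2$ over the present bonds in $B$. Lemma~\ref{korn}(a) bounds the spokes. Thus $\|s\|_{\ell^2(B)}$ is at most an absolute constant, which we take as $M_0$.

Finally, \eqref{l1} and Lemma~\ref{korn}(b) give $\|Du\|_\infty\le C_1(1+\ell^{-3}\log n)$.
\end{proof}

\section{The reduced energy}\label{s:red}
\subsection{Solutions with prescribed centers}
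Let $Z_k=\partial_k(\chi y_{\bar c})$ for $k=1,2,3$, where $\chi$ is a radial cutoff equal to $1$ on a large ball. Then
\begin{equation}\label{Z}
\int Z_k=0,\qquad\int y_\theta\cdot Z_k=0,\qquad\int\partial_ly_{\bar c}\cdot Z_k=\varkappa\delta_{kl}\quad\text{with }\varkappa>0.
\end{equation}
For a set of well separated centers $X=\{x_i\}$, define
\[
\Pi_X(c)=\frac12\sum_{i,k}\Big(\int c\cdot Z_k(\cdot-x_i)\Big)^2,\qquad P_Xc=\sum_{i,k}\Big(\int c\cdot Z_k(\cdot-x_i)\Big)Z_k(\cdot-x_i).
\]
We first solve the penalized system
\begin{equation}\label{pen}
-\Delta y+\nabla W_\theta(c)+z\psi+P_Xc=0,\qquad-\Delta\psi=\ve^3z\cdot y,\qquad c=\theta\one+y,
\end{equation}
near the superposition $Y^0=(y^0,\psi^0)=\sum_iY_\theta(\cdot-x_i)$. Set
\[
\mathcal L_t(\eta,\varphi)=\big(-\Delta\eta+(f''(c)+t)\eta+z\varphi+P_X\eta,\ -\Delta\varphi-\ve^3z\cdot\eta\big).
\]
Let $t_1$ be a bound for $|f''|$ on a neighborhood of the range of the droplet.

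\begin{lemma}\label{lin}
There are $\gamma\in(0,\alpha/2)$ and $\delta_0,t_0,C>0$ with the following property. Suppose that the points of $X\subset\R^3$ have mutual distances at least $1/\delta_0$, and that
\[
|\theta-\bar c|+\|c-\theta\one-y^0\|_\infty\le\delta_0,\qquad -t_0\le t\le t_1.
\]
Let $w>0$ satisfy $|\nabla\log w|\le\gamma$. Then, whenever $wY$ is bounded,
\[
\|wY\|_\infty+\|w\nabla Y\|_\infty\le C\|w\mathcal L_tY\|_\infty .
\]
\end{lemma}
\begin{proof}
By interior estimates it suffices to bound $\|wY\|_\infty$. Suppose that this fails along a sequence with $\gamma,\delta_0,t_0\to0$ and $C\to\infty$. Normalize, and recenter at points where $w|Y|$ is at least half of its supremum. In the limit we get a nonzero bounded solution of $\mathcal L_tY=0$ with $t\ge0$ and $\theta=\bar c$. The limiting $X$ is either empty or a single point, and in the second case $c$ is the droplet.

For $X=\emptyset$, the symbol of $\mathcal L_t$ has determinant
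\[
\det B\cdot(|k|^2+\ve^3z\cdot B^{-1}z)>0,\qquad B=|k|^2+t+f''(\bar c\one).
\]
So this operator has an exponentially decaying fundamental solution and no bounded null function. In the case of one point, it follows that $Y=(\eta,\varphi)$ decays exponentially. Testing with $\eta$ gives
\[
\mathcal Q(\eta)+t\|\eta\|_2^2+2\Pi_X(\eta)=0.
\]
Proposition~\ref{drop}(a) and \eqref{Z} force $\eta=0$, and then $\varphi=0$. This is a contradiction.
\end{proof}

Set $K=K_0+2$. We call $(V,u)$ \emph{admissible} if $|D_bu|\le K$ on all present bonds. For a large spacing $R$, let $L=nR/\sqrt2$ and place the centers at
\[
x_i=\frac R{\sqrt2}\,i+\frac{u_i}{\alpha(\bar c)},\qquad i\in\Lambda_n\setminus V .
\]
We restrict $\theta$ to $|\theta-\bar c|\le R^{-2}$, so that $\alpha(\theta)R=\alpha(\bar c)R+O(1/R)$. \emph{In the rest of this section, constants do not depend on $R$, $n$, $\ell$, $V$, or $u$.}

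The centers are at least $R-C$ apart. By \eqref{tail} and \eqref{Z}, the residual of $Y^0$ in \eqref{pen} is $O(e^{-\alpha R})$ uniformly. On periodic functions, $\mathcal L_0$ has index zero, so it is invertible by Lemma~\ref{lin}. The contraction principle gives a locally unique $L$-periodic solution of \eqref{pen} with
\begin{equation}\label{corr}
\|Y-Y^0\|_{C^1}\le Ce^{-\alpha R}.
\end{equation}
It depends smoothly on $(X,\theta)$ and commutes with translations. Differentiating \eqref{pen} and using Lemma~\ref{lin}, we see that its derivatives of any fixed order in $\theta$ or in one center are bounded in $C^1$. With exponential weights we also get
\begin{equation}\label{dec}
|\nabla_{x_k}Y|+|\nabla_{x_k}\nabla Y|\le Ce^{-\gamma\dist(x,x_k)},\qquad|\partial_\theta Y|\le Ce^{-\gamma\dist(x,X)} .
\end{equation}

The solution is neutral, so its mean is $\m\one$ for a number $\m$. Define
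\[
\mathcal G=F[c]+\Pi_X(c)-\nabla f(\theta\one)\cdot\int_\Omega(c-\bar c\one),\qquad E(V,u,\theta)=\mathcal G/\phi_{\bar c}(R),
\]
where
\[
\phi_\theta(r)=4\pi(\ve^{-3}-|a|^2)A^2\,\frac{e^{-\alpha r}}r>0 .
\]

\subsection{Convexity and locality}
\begin{proposition}\label{red}
For large $R$ and admissible configurations, the following hold.
\begin{enumerate}
\item[(a)] $|\nabla_{u_i}E-\nabla_{u_i}\Phi_V|\le C/R$, and $\nabla_u^2E[\xi,\xi]\ge C^{-1}\|D\xi\|_2^2$ for all $\xi$.
\item[(b)] $\m=\theta+O(R^{-3})$ and $\partial_\theta\m=1+O(R^{-3})$. For fixed $V$, the values of $\nabla_{u_i}E$ and of $\m$ at $(u,\theta)$ and $(u',\theta')$ differ by at most $C(\|u-u'\|_\infty+R|\theta-\theta'|)$.
\item[(c)] There is a decomposition $L^3\m=\sum_i\m_i$ with the following property. Suppose that two configurations, with the same $R$ and $\theta$ but possibly different periods, agree at all sites within distance $d\ge C$ of $i$. Then their values of $\nabla_{u_i}E$, and of $\m_i$, differ by at most $e^{-d}$.
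\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: Forces as stresses.} Since $c$ is a critical point of the expression defining $\mathcal G$ among neutral fields,
\begin{equation}\label{force}
\nabla_{x_i}\mathcal G=(\nabla_{x_i}\Pi_X)(c)=\int_{B(x_i,R/4)}(P_Xc)\cdot\nabla c .
\end{equation}
Introduce the stress tensor
\[
T_{kl}=\partial_ky\cdot\partial_ly-\ve^{-3}\partial_k\psi\,\partial_l\psi-\delta_{kl}\Big(\frac12|\nabla y|^2+W_\theta(c)+\psi\,z\cdot y-\frac{|\nabla\psi|^2}{2\ve^3}\Big).
\]
By \eqref{pen}, $\operatorname{div}T=(P_Xc)\cdot\nabla c$.

We choose a partition of unity that moves with the centers. Let $\chi^+$ and $\chi^-$ be smooth cutoffs equal to $1$ on $[0,2]$ and on $[0,0.48]$, and supported in $[0,3]$ and in $[0,0.49]$, respectively. Set
\[
\tilde\chi_i=\chi^+(|x-x_i|/R)\prod_{j\ne i}\big(1-\chi^-(|x-x_j|/R)\big),\qquad\chi_i=\tilde\chi_i\Big/\sum_j\tilde\chi_j .
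\]
The denominator is at least $1$, and $\chi_i=\delta_{ij}$ on $B(x_j,0.48R)$. Then \eqref{force} becomes $\nabla_{x_i}\mathcal G=-\int T\nabla\chi_i$.

Let $\Psi=A\sum_je^{-\alpha|x-x_j|}/|x-x_j|$, summed over all periodic images. By \eqref{mode}, the quadratic part of $T$ at the field $(-a,1)\Psi$ is
\[
T^0=-(\ve^{-3}-|a|^2)\Big(\nabla\Psi\otimes\nabla\Psi-\frac12(|\nabla\Psi|^2+\alpha^2\Psi^2)I\Big).
\]
This tensor is divergence free away from the centers. Computing its flux through a small sphere around $x_i$, we find $-\int T^0\nabla\chi_i=\nabla_{x_i}\mathcal G^0$, where $\mathcal G^0$ is the periodic pair energy with potential $\phi_\theta$. Hence $\mathcal R=\mathcal G-\mathcal G^0$ satisfies
\[
\nabla_{x_i}\mathcal R=\sum_j\Sigma_{ij},\qquad\Sigma_{ij}=\int(T-T^0)(\chi_i\nabla\chi_j-\chi_j\nabla\chi_i).
\]
The $\Sigma_{ij}$ are antisymmetric in $i,j$, invariant under translations of $X$, and zero unless $\dist(x_i,x_j)\le6R$.

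\emph{Step 2: The remainder.} On the support of the integrand, \eqref{tail} and \eqref{corr} give, with first derivatives,
\[
|Y|\le Ce^{-0.48\alpha R},\qquad|Y-(-a,1)\Psi|\le Ce^{-0.67\alpha R}.
\]
Therefore $|\Sigma_{ij}|\le Ce^{-1.1\alpha R}$. This bound also holds with $K+1$ in place of $K$. The $30$th derivative of $\Sigma_{ij}$ in $\theta$, or in one coordinate of one center, is bounded by a power of $R$. By the Landau--Kolmogorov inequality on an interval of length $e^{-1.1\alpha R/30}$,
\[
|\partial_\theta\Sigma_{ij}|+|\nabla_{x_k}\Sigma_{ij}|\le Ce^{-1.05\alpha R}.
\]
When $\dist(x_i,x_k)>6R$, \eqref{dec} also gives $|\nabla_{x_k}\Sigma_{ij}|\le CR^3e^{-\gamma(\dist(x_i,x_k)-3R)}$. We use the second bound outside a fixed lattice distance from $i$ and obtain
\begin{equation}\label{sig}
|\nabla_{x_k}\Sigma_{ij}|\le Ce^{-1.05\alpha R}(1+\dist(i,k))^{-10}.
\end{equation}
Antisymmetry and translation invariance give
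\[
\nabla^2\mathcal R[\xi,\xi]=\frac12\sum_{i,j,k}(\xi_i-\xi_j)\cdot(\nabla_{x_k}\Sigma_{ij})(\xi_k-\xi_i).
\]
Writing each difference as a sum along bonds, we deduce from \eqref{sig} that
\[
|\nabla^2\mathcal R[\xi,\xi]|\le Ce^{-1.05\alpha R}\|D\xi\|_2^2.
\]

\emph{Step 3: Proof of (a) and (b).} Pairs in $\mathcal G^0$ that are not bonds have distance at least $\sqrt2R-C$. They obey the same bounds as $\mathcal R$. For a bond $b=(i,j)$,
\[
\phi_\theta(|x_i-x_j|)/\phi_{\bar c}(R)=e^{-s_b(u)}+O(1/R),
\]
and this holds with two derivatives in $D_bu$. This proves the gradient estimate. It also gives
\[
\nabla_u^2E[\xi,\xi]\ge e^{-K}\sum_{b\ \rm present}s_b(\xi)^2-\frac CR\|D\xi\|_2^2,
\]
and Lemma~\ref{korn}(a) completes the proof of (a). The Lipschitz bound for $\nabla_{u_i}E$ follows from Step 2 and the explicit form of $\mathcal G^0$. The assertions on $\m$ follow by integrating \eqref{corr} and \eqref{dec}, since there are $O(R^{-3})$ centers per unit volume.

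\emph{Step 4: Proof of (c).} Put $\m_i=\int\chi_ic^1$. Regard both solutions $Y$ and $Y'$ as functions on $\R^3$. Their centers coincide in $B(x_i,dR/2)$. By \eqref{corr}, $|Y-Y'|\le o(1)$ on $B(x_i,dR/3)$ as $R\to\infty$. Let $\mathcal L_0$ be the linearization at $Y$. Then $|\mathcal L_0(Y-Y')|\le o(1)|Y-Y'|$ on this ball, and $|\mathcal L_0(Y-Y')|\le C$ elsewhere. Lemma~\ref{lin} with $w=e^{-\gamma|x-x_i|}$ gives
\[
|Y-Y'|\le Ce^{\gamma|x-x_i|-\gamma dR/3}.
\]
By \eqref{force}, $\nabla_{u_i}E$ and $\m_i$ change by at most $CR^3e^{(\alpha+3\gamma)R-\gamma dR/3}$. This is at most $e^{-d}$ when $d$ and $R$ exceed fixed constants.
\end{proof}

\subsection{The mass constraint}
By Proposition~\ref{red}(b), there is a unique $\theta=\theta(V,u)$ with $\m=\bar c$. We denote the corresponding field by $c_{V,u}\in\mathcal A$, and set $\mathcal E_V(u)=E(V,u,\theta(V,u))$. We have
\[
\partial_\theta\mathcal G=-L^3\big(\one\cdot f''(\theta\one)\one\big)(\m-\bar c),
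\]
so $\theta(V,u)$ maximizes $E$ over $\theta$. Hence $\nabla\mathcal E_V=\nabla_uE$ at $\theta(V,u)$, and Proposition~\ref{red}(a) gives
\begin{equation}\label{cvx}
\mathcal E_V(u')\ge\mathcal E_V(u)+\nabla\mathcal E_V(u)\cdot(u'-u)+C^{-1}\|D(u'-u)\|_2^2
\end{equation}
for admissible $u$ and $u'$. Let $u'$ minimize $\mathcal E_V$ over the admissible set, which is compact modulo constants. The forces sum to zero, and Poincar\'e's inequality bounds $u'-u$, modulo constants, by $Cn^{5/2}\|D(u'-u)\|_2$ in $\ell^1$. So \eqref{cvx} yields
\begin{equation}\label{newton}
\|D(u'-u)\|_2\le Cn^{5/2}\|\nabla\mathcal E_V(u)\|_\infty .
\end{equation}
If $\|Du'\|_\infty<K$, then $u'$ is a critical point.

\section{The equilibria and their properties}\label{s:eq}
\subsection{Exponential multiplicity}
\begin{theorem}\label{count}
Let $\ell$ be a sufficiently large even integer, let $n_0=\ell^4$, and let $R\in[n_0^3,2n_0^3]$. For every $n=2^kn_0$ with $k\ge0$, there are at least $\exp(n^3/(2\ell^3))$ vacancy sets $V\subset\Lambda_n$ for which $\mathcal E_V$ has a critical point with $\|Du\|_\infty\le K-1$.
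\end{theorem}
\begin{proof}
Put $n_k=2^kn_0$ and
\[
K_k=K_0+\frac12+\sum_{j<k}n_j^{-4}\le K-1.
\]
Let $N_k$ be the number of vacancy sets in $\Lambda_{n_k}$ that have a critical point with $\|Du\|_\infty\le K_k$.

At the displacement given by Lemma~\ref{seed}, $\|\nabla\mathcal E_V\|_\infty\le C/R$. By \eqref{newton}, there is a critical point within $Cn_0^{-1/2}$ of it. Thus every $V$ counts at the first level, and $N_0=2^{(n_0/\ell)^3}$.

Now let $n=n_k$, $d=10\log n$, and $\delta=n^{-10}$. For each of the $N_k$ vacancy sets, choose a critical point. Normalize it by $u_{(1,1,0)}=0$, so that $|u_i|\le Cn$. The \emph{collar} is the set of sites within distance $d$ of one of the planes $\{i_m\in n\Z\}$, $m=1,2,3$. It has at most $Cn^2\log n$ sites per period. We classify the configurations according to
\begin{itemize}
\item the part of $V$ in the collar,
\item the values of $u$ in the collar, up to an error $\delta$, and
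\item the value of $\theta(V,u)$, up to an error $\delta$.
\end{itemize}
There are at most $\exp(Cn^2\log^2n)$ classes. So some class has at least $N_k\exp(-Cn^2\log^2n)$ members.

Fix a member $(V^*,u^*)$ of this class, and let $\theta^*=\theta(V^*,u^*)$. In every member, replace $u$ by $u^*$ on the collar. We call the modified configurations \emph{tiles}. They agree exactly on the collar and satisfy $\|Du\|_\infty\le K_k+C\delta$. By Proposition~\ref{red}(b), each tile satisfies
\begin{equation}\label{tile}
\|\nabla_uE\|_\infty+|\m-\bar c|\le CR\delta\qquad\text{at }\theta=\theta^* .
\end{equation}

Fill each of the eight subcubes of $\Lambda_{2n}$ with an arbitrarily chosen tile. Within distance $d$ of any subcube, the resulting configuration agrees with the periodic extension of the tile placed there. It is therefore admissible, with the same bound on $Du$. By Proposition~\ref{red}(c) and $e^{-d}=\delta$, it satisfies \eqref{tile} as well. Its own value of $\theta$ is thus within $CR\delta$ of $\theta^*$, and Proposition~\ref{red}(b) gives
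\[
\|\nabla\mathcal E_V\|_\infty\le CR^2\delta .
\]
In fact one factor $R$ can be saved here. The bound for $\m$ in (b) holds with $|\theta-\theta'|$ in place of $R|\theta-\theta'|$, because $\partial_\theta\m=1+O(R^{-3})$. So $|\m-\bar c|\le C\delta$ in \eqref{tile}, the value of $\theta$ moves by at most $C\delta$, and
\[
\|\nabla\mathcal E_V\|_\infty\le CR\delta\le Cn^{-7}.
\]
By \eqref{newton}, there is a critical point with $\|Du\|_\infty\le K_k+Cn^{-9/2}\le K_{k+1}$.

Different choices of tiles give different vacancy sets. Hence
\[
N_{k+1}\ge\big(N_k\,e^{-Cn_k^2\log^2n_k}\big)^8 .
\]
Since $n_{k+1}^3=8n_k^3$, we obtain
\[
\frac{\log N_k}{n_k^3}\ge\frac{\log2}{\ell^3}-C\sum_{j\ge0}\frac{\log^2n_j}{n_j}\ge\frac{\log2}{\ell^3}-\frac{C\log^2\ell}{\ell^4}.
\]
The constant $C$ does not depend on $\ell$, so the right side is at least $1/(2\ell^3)$ for large $\ell$.
\end{proof}

\subsection{Stability and energy barriers}
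\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\ell$ as in Theorem~\ref{count}. Constants may now depend on $\ell$, but not on $L$. Every $L\ge n_0^4$ has the form $nR/\sqrt2$ with $n=2^kn_0$ and $R\in[n_0^3,2n_0^3]$. Among the vacancy sets of Theorem~\ref{count}, keep one from each class under lattice translations and the $48$ symmetries of the cube. At least $\exp(n^3/(2\ell^3))/(48n^3)$ remain. This exceeds $\exp(S_0L^3)$ for some $S_0>0$ and all large $L$.

Let $u$ be the critical point for one of these sets $V$, and let $c=c_{V,u}$. By \eqref{force},
\[
0=\sum_k\Big(\int c\cdot Z_k(\cdot-x_i)\Big)\int\partial_lc\cdot Z_k(\cdot-x_i)\qquad\text{for all }i,l .
\]
The second factor is close to $\varkappa\delta_{kl}$. So $P_Xc=0$, and $c$ is an equilibrium.

Next, let $u'$ be admissible, with centers $X'$. Consider the Hessian of $F+\Pi_{X'}$ at $c_{V,u'}$ on perturbations of mean zero. Its lowest eigenvalue on the larger space of neutral perturbations is at least $-t_1$. An eigenfunction with eigenvalue $-t$ gives a null function of $\mathcal L_t$, since the multiplier of the neutrality constraint can be absorbed in $\varphi$. By Lemma~\ref{lin}, the lowest eigenvalue exceeds $t_0$. The Hessian therefore controls the $H^1$ norm, uniformly in $L$.

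Let $c'\in\mathcal A$ and $\eta=c'-c_{V,u'}$. The Taylor remainder of $f$ beyond second order is at least $-C|\eta|^3$, including where $c'$ vanishes. Also $\|\eta\|_3^3\le C\|\eta\|_2\|\eta\|_{H^1}^2$. Combining this with \eqref{cvx}, we find $\delta_1>0$, independent of $L$, such that
\begin{equation}\label{well}
F[c']\ge F[c]+C^{-1}\big(\|c'-c_{V,u'}\|_{H^1}^2+\|D(u'-u)\|_2^2\big)
\end{equation}
whenever
\begin{equation}\label{mod}
u'\text{ is admissible},\qquad\|c'-c_{V,u'}\|_2\le\delta_1,\qquad\Pi_{X'}(c')=0 .
\end{equation}
The last condition consists of three equations for each center. For small $\delta_1$, their Jacobian matrix is close to $\varkappa I$. By the implicit function theorem, every $c'\in\mathcal A$ that is close to $c$ in $L^2$ has centers satisfying \eqref{mod}. So \eqref{well} proves (i).

Now consider an $L^2$-continuous path that starts near $c$ and on which $F\le F[c]+b_0$. The centers can be continued along it as long as the inequalities in \eqref{mod} are strict. For small $b_0$, independent of $L$, \eqref{well} gives
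\[
\|c'-c_{V,u'}\|_2\le\delta_1/2,\qquad\|D(u'-u)\|_2\le1/2.
\]
Hence \eqref{mod} and \eqref{well} hold along the whole path. This proves (iii), since $F$ is continuous on $\mathcal A$ in $H^1$.

Suppose that such a path ends at an isometric image of a member with vacancy set $\tilde V$. For small $\delta_1$, the droplets of this image match those of $c_{V,u'}$ one to one, within distance $1$. The positions of the droplets determine the bonds and their lattice directions, and the graph of present bonds is connected. So $\tilde V$ is obtained from $V$ by a lattice translation and a symmetry of the cube, and the two members coincide. Taking a constant path shows that distinct members are not isometric. Starting the path from the endpoint with the larger energy proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainOK}]
Replace $z$ and $\one$ by the scalar $1$. Lemma~\ref{wells} holds with $p=-1$, $q=1$, and $U(s)=-\tanh(s/\sqrt2)$. The equations \eqref{EL} and \eqref{pen} keep their form, and the proof of Proposition~\ref{drop} applies unchanged. In Sections~\ref{s:red} and~\ref{s:eq} we fix $\theta=\bar c$. The Poisson equation then forces $y$ to have mean zero, so the adjustment of $\theta$ is omitted. The remaining arguments are the same.
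\end{proof}

\subsection{Stationary states of the numerical scheme}
The scheme of~\cite{QWZ} uses the centered finite difference energy $F_h$ on a uniform grid of mesh size $h$. It has the form
\[
\frac{c^{m,l+1}-c^{m,l}}{\Delta t}=\epsilon^m\nabla_h\cdot\big(\check c^{m,l}\nabla_h\mu^{m,l+1}\big).
\]
Here $\check c^{m,l}$ is an average of neighboring values, and $\mu^{m,l+1}$ comes from a convex splitting of $F_h$. It reduces to the gradient of $F_h$ when $c^{l+1}=c^l$. The scheme is uniquely solvable for positive data~\cite{QWZ}.

\begin{corollary}
In the setting of Theorem~\ref{main}, fix $L\ge L_0$. On all sufficiently fine grids, $F_h$ has at least $\exp(S_0L^3)$ positive local minimizers with mean $\bar c\one$. They are stationary states of the scheme for every $\Delta t>0$.
\end{corollary}
\begin{proof}
Identify grid functions with piecewise constant functions. Choose disjoint closed $L^2$ neighborhoods of the translation orbits of the equilibria, small enough for (i) to apply. In the neighborhood of $c$, minimize $F_h$ over the nonnegative grid functions with mean $\bar c\one$. Cell averages of $c$ show that the minima have upper limit at most $F[c]$. The minimizers have bounded discrete gradients, so they are precompact in $L^2$. Any limit $c'$ belongs to $\mathcal A$ and satisfies $F[c']\le\liminf F_h$. By (i), it is a translate of $c$. So for small $h$ the minimizer lies in the interior of the neighborhood. It is positive because of the logarithms. Its discrete chemical potentials are therefore constant, and it is a fixed point of the scheme.
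\end{proof}

\section{Concluding remarks}\label{s:con}
We have shown that the PNPCH and Ohta--Kawasaki energies in three dimensions have a positive entropy of stable equilibria per unit volume, with no disorder in the equations. The barriers between these equilibria do not shrink as the sample grows. In this regime, an energy decreasing evolution can stop permanently at any of exponentially many states, depending on its initial data. For the scheme of~\cite{QWZ}, this multiplicity is not an artifact of the grid, since it persists under refinement.

The constants $S_0$ and $b_0$ given by the proof are very small, and we do not estimate how likely random initial data are to reach one of these states. The equilibria have disordered vacancies but keep the orientation of an underlying lattice. Our construction does not cover the symmetric case $g^{11}=g^{22}$, in which the labyrinths of~\cite{QWZ} were computed. Whether that case also has exponentially many stable equilibria is left open. The tiling argument of Theorem~\ref{count} uses only convexity, locality, and one cell with sufficiently many equilibria, so it may be useful there as well.

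\begin{thebibliography}{99}\small
\bibitem{AFM} E. Acerbi, N. Fusco, and M. Morini. Minimality via second variation for a nonlocal isoperimetric problem. \emph{Comm. Math. Phys.}, 322:515--557, 2013.
\bibitem{ACO} G. Alberti, R. Choksi, and F. Otto. Uniform energy distribution for an isoperimetric problem with long-range interactions. \emph{J. Amer. Math. Soc.}, 22:569--605, 2009.
\bibitem{Cri} R. Cristoferi. On periodic critical points and local minimizers of the Ohta--Kawasaki functional. arXiv:1511.04956.
\bibitem{EOS} V. Ehrlacher, C. Ortner, and A. V. Shapeev. Analysis of boundary conditions for crystal defect atomistic simulations. \emph{Arch. Ration. Mech. Anal.}, 222:1217--1268, 2016.
\bibitem{FW} A. Floer and A. Weinstein. Nonspreading wave packets for the cubic Schr\"odinger equation with a bounded potential. \emph{J. Funct. Anal.}, 69:397--408, 1986.
\bibitem{Gav} N. Gavish. Poisson--Nernst--Planck equations with steric effects: non-convexity and multiple stationary solutions. \emph{Physica D}, 368:50--65, 2018.
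\bibitem{GLE} N. Gavish, C. Liu, and B. Eisenberg. Do bistable steric Poisson--Nernst--Planck models describe single-channel gating? \emph{J. Phys. Chem. B}, 122:5183--5192, 2018.
\bibitem{GY} N. Gavish and A. Yochelis. Theory of phase separation and polarization for pure ionic liquids. \emph{J. Phys. Chem. Lett.}, 7:1121--1126, 2016.
\bibitem{HLLE} T.-L. Horng, T.-C. Lin, C. Liu, and B. Eisenberg. PNP equations with steric effects: a model of ion flow through channels. \emph{J. Phys. Chem. B}, 116:11422--11441, 2012.
\bibitem{KKV} W. D. Kalies, J. Kwapisz, and R. C. A. M. VanderVorst. Homotopy classes for stable connections between Hamiltonian saddle-focus equilibria. \emph{Comm. Math. Phys.}, 193:337--371, 1998.
\bibitem{KMN} H. Kn\"upfer, C. B. Muratov, and M. Novaga. Emergence of non-trivial minimizers for the three-dimensional Ohta--Kawasaki energy. arXiv:1811.03499.
\bibitem{MS} A. Monteil and F. Santambrogio. Metric methods for heteroclinic connections. \emph{Math. Methods Appl. Sci.}, 41:1019--1024, 2018.
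\bibitem{Mur} C. B. Muratov. Theory of domain patterns in systems with long-range interactions of Coulomb type. \emph{Phys. Rev. E}, 66:066108, 2002.
\bibitem{OK} T. Ohta and K. Kawasaki. Equilibrium morphology of block copolymer melts. \emph{Macromolecules}, 19:2621--2632, 1986.
\bibitem{QWZ} Y. Qian, C. Wang, and S. Zhou. A positive and energy stable numerical scheme for the Poisson--Nernst--Planck--Cahn--Hilliard equations with steric interactions. \emph{J. Comput. Phys.}, 426:109908, 2021. arXiv:2002.09690.
\bibitem{QT} A. Quas and P. Trow. Subshifts of multi-dimensional shifts of finite type. \emph{Ergodic Theory Dynam. Systems}, 20:859--874, 2000.
\bibitem{Reg} D. Reggiani. Global minimality of lamellae for isotropic Ohta--Kawasaki and Yukawa energies. arXiv:2610.08485, 2026.
\bibitem{RW} X. Ren and J. Wei. Spherical solutions to a nonlocal free boundary problem from diblock copolymer morphology. \emph{SIAM J. Math. Anal.}, 39:1497--1535, 2008.
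\bibitem{SW} J. Schmalian and P. G. Wolynes. Stripe glasses: self-generated randomness in a uniformly frustrated system. \emph{Phys. Rev. Lett.}, 85:836--839, 2000.
\bibitem{Sti} F. H. Stillinger. Exponential multiplicity of inherent structures. \emph{Phys. Rev. E}, 59:48--51, 1999.
\bibitem{TS} S. Torquato and F. H. Stillinger. Jammed hard-particle packings: from Kepler to Bernal and beyond. \emph{Rev. Mod. Phys.}, 82:2633--2672, 2010.
\bibitem{ZM} S. Zelik and A. Mielke. Multi-pulse evolution and space-time chaos in dissipative systems. \emph{Mem. Amer. Math. Soc.}, 198(925), 2009.
\end{thebibliography}
\end{document}
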